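\documentclass[11pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bdry}{\partial}
\newcommand{\bs}{\boldsymbol}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}

\begin{document}

\title[HF=ECH via nice diagrams]{The equivalence of Heegaard Floer homology and embedded contact homology via nice diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of the isomorphism $\widehat{HF}(-M)\simeq\widehat{ECH}(M)$ and of the stabilization theorem of Colin, Ghiggini and Honda. The isomorphism is obtained by cancelling generators of an ECH complex until the complex of a nice Heegaard diagram is left. It respects Spin$^c$-structures and contact classes. We do not identify it with the open-closed map.
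\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected, oriented $3$-manifold. Fix an open book $(S,\hh)$ for $M$ with connected binding $K$ and page of genus $g$. Let $N$ be its mapping torus and $\xi$ the contact structure it supports. Coefficients are in $\F=\Z/2\Z$.

Colin, Ghiggini and Honda \cite{CGH1,CGH2} proved that $\widehat{HF}(-M)\simeq\widehat{ECH}(M)$. They construct chain maps
$$\Phi:\widehat{CF}(S,{\bf a},\hh({\bf a}))\to PFC_{2g}(N),\qquad \Psi:PFC_{2g}(N)\to\widehat{CF}(S,{\bf a},\hh({\bf a})),$$
show by two long degeneration arguments that these are quasi-isomorphisms, and then deduce that $PFH_{2g}(N)\simeq\widehat{ECH}(M)$. We reach both isomorphisms by another route.

\begin{thm}[Isomorphism]\label{thm: iso}
For every $A\in H_1(M;\Z)$ there is an isomorphism
$$\widehat{HF}(-M,\mathfrak s_\xi+PD(A))\simeq\widehat{ECH}(M,\xi,A).$$
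For $A=0$ it takes the Heegaard Floer contact class to the ECH contact class.
\end{thm}

\begin{thm}[Stabilization]\label{thm: stab}
The stabilization map $\mathfrak I_j:ECC_j(N)\to ECC_{j+1}(N)$ is a quasi-isomorphism for every $j\geq 2g$. Consequently $\widehat{ECH}(M)\simeq PFH_{2g}(N)$.
\end{thm}

No assumption on elliptic periodic points is needed, and no result of \cite{CGH2} is used.

\s\n{\em What is not proved.} In one respect we fall short of the quasi-isomorphism theorem of \cite{CGH2}: we do not prove that the particular maps $\Phi$ and $\Psi$ are quasi-isomorphisms. Our isomorphism is constructed differently, and we have not compared it with $\Phi$. The two theorems above do show that $\Phi_*$ and $\Psi_*$ act between spaces of the same finite dimension. A reader who needs these maps themselves, as in the passage to the plus version in \cite{CGH3}, therefore needs only one of the two degeneration arguments, either Section~3 or Section~4 of \cite{CGH2}.

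\s\n{\em The method.} Starting from a nice Heegaard diagram, we build a contact form whose Reeb orbits are cyclic words in the crossings. Every Heegaard Floer generator is then an orbit set. A Reeb trajectory passes through each region of the diagram, so every holomorphic curve has a nonnegative domain, and the ECH index equals the Maslov index of that domain. If we discard the curves whose domains meet a chosen set of regions, we get the ECH complex of a manifold with more sutures, whose rank is easy to bound. One such bound forces all the superfluous orbit sets to cancel. A second forces every empty bigon and rectangle to be counted. The only property of holomorphic curves that enters directly is positivity of intersections.

The deep input is Taubes' isomorphism between ECH and monopole Floer homology \cite{Ta}, in the sutured form of Theorem~\ref{thm: ECH=SHM}. That statement does not involve Heegaard Floer homology. The proof in \cite{CGH1,CGH2} also relies on Taubes' theorem, for the invariance of ECH.

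\s\n{\em Earlier work.} The closest precedent is due to Baldwin, Li and Ye \cite{BLY}. They drill tunnels through the regions of a Heegaard diagram in order to bound sutured instanton homology by the number of generators; Lemma~\ref{lemma: no inner} is the monopole version of their count. The description of orbits after surgery by cyclic words comes from Bourgeois, Ekholm and Eliashberg \cite{BEE}. Avdek \cite{Av} made it explicit in dimension three and also used intersections with vertical Reeb lines to constrain curves. Filtering sutured ECH by a Reeb trajectory goes back to \cite{CGHH}. Kutluhan, Lee and Taubes \cite{KLT} also start from a flow adapted to a Heegaard diagram, but they analyze its holomorphic curves directly. What we add is the recovery of the whole differential from rank bounds.

\s\n{\em Organization of this paper.} Section~\ref{section: recollections} lists the results we quote. The two rank bounds are established in Section~\ref{section: rank}. Theorem~\ref{thm: iso} is proved in Section~\ref{section: complex} and Theorem~\ref{thm: stab} in Section~\ref{section: stab}.

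\section{Recollections}\label{section: recollections}

\subsection{Heegaard diagrams and open books}\label{subsection: diagrams}

A {\em diagram} is a connected balanced sutured Heegaard diagram $\HH=(\Sigma,\bs\alpha,\bs\beta)$ \cite{Ju}. We write $\G(\HH)$ for its set of generators, and view a generator as a $\{0,1\}$-valued function on the set $\bs\alpha\cap\bs\beta$ of {\em crossings}. A region is {\em inner} if it misses $\bdry\Sigma$. A {\em domain} is an integer combination of inner regions.

A quadrant at a crossing $v$ is {\em positive} if its oriented boundary reaches $v$ along $\bs\beta$ and leaves along $\bs\alpha$, and {\em negative} otherwise. For a domain $D$, let $n_v(D)$ be the average of the four multiplicities at $v$. Let $\delta D(v)$ be the sum of the multiplicities in the positive quadrants minus the sum in the negative ones. Sums of $\delta D$ along a curve telescope. In particular, $\delta D$ sums to zero over any curve, and over any arc of a curve whose ends lie outside the closed support of $D$.

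We say that $D$ goes from ${\bf x}$ to ${\bf y}$ if $\delta D={\bf x}-{\bf y}$. By \cite{Li}, its Maslov index is then
$$\mu(D)=e(D)+\sum_v({\bf x}(v)+{\bf y}(v))\,n_v(D),$$
where $e$ is the Euler measure.

Next we recall the diagram of an open book \cite{HKM1}. Choose a basis of arcs $a_1,\dots,a_{2g}$ for $S$. Let $b_i$ be the image under $\hh$ of a pushoff of $a_i$ whose endpoints have been moved slightly in the positive direction of $\bdry S$. Each endpoint of $a_i$ is joined to the nearby endpoint of $b_i$ by a {\em short interval} of $\bdry S$. For each $i$, attach a band to $S$ along neighborhoods of the two short intervals. Close up $a_i$ and $b_i$ in this band to curves $\alpha_i$ and $\beta_i$ which cross there once, at a point $o_i$.

The resulting diagram $\HH$, oriented like $S$, computes $\widehat{HF}(-M)$, and ${\bf o}=\{o_1,\dots,o_{2g}\}$ represents the contact class. The positive quadrants at $o_i$ meet $\bdry\Sigma$. The two negative quadrants, which contain the short intervals, will be called {\em lobes}. We write $V$ for the set of crossings in $S$.

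\begin{thm}\label{thm: nice}\mbox{}
\begin{enumerate}
\item {\em (Plamenevskaya \cite{Pl})} After an isotopy of $\hh$ relative to $\bdry S$, every inner region of $\HH$ is a bigon or a square.
\item {\em (Sarkar and Wang \cite{SW}; see also \cite[Proposition~6.10]{OSS})} In such a diagram, a domain $D\geq0$ from ${\bf x}$ to ${\bf y}$ has $\mu(D)=1$ if and only if it is an {\em empty polygon}. This means an embedded closed bigon or rectangle with convex corners and multiplicity one, which meets ${\bf x}$ only in its positive corners. The differential counts each empty polygon once.
\end{enumerate}
\end{thm}

Let $\kappa_i\subset\bdry(S\times[-1,1])$ be the curve formed by $a_i\times\{1\}$, $b_i\times\{-1\}$ and an arc over each of the two short intervals. Let $M(1)$ be the complement of a Darboux ball in $M$, with one suture. We use two facts about contact handles; see \cite{HKM2} and \cite[Section~4]{BS}.
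\begin{enumerate}
\item[(C1)] Attaching contact $2$-handles along the $\kappa_i$ to the standard contact handlebody $S\times[-1,1]$ gives $(M(1),\xi)$. Up to orientation, the underlying sutured manifold has diagram $\HH$. The last statement remains true if disks disjoint from the arcs are removed from both $S$ and $\Sigma$.
\item[(C2)] Let $\kappa$ be a Legendrian curve on a convex boundary which meets the dividing set twice. Contact $(+1)$-surgery on an interior pushoff of $\kappa$ has the same effect as attaching a contact $2$-handle along $\kappa$ and then a contact $1$-handle.
\end{enumerate}

For a generator ${\bf x}$, the upward segments $\{v\}\times[-1,1]$, $v\in{\bf x}\cap V$, close up along arcs of the $\kappa_i$ to a cycle. Its class $A({\bf x})\in H_1(M)$ is the usual difference class between ${\bf x}$ and ${\bf o}$ \cite{OS}. Thus ${\bf x}$ belongs to the Spin$^c$-structure $\mathfrak s_\xi+PD(A({\bf x}))$.

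\subsection{Sutured ECH}\label{subsection: ECH}

Let $X$ be a sutured contact manifold with a nondegenerate adapted contact form. Let $J$ be a generic tailored almost complex structure on $\R\times X^*$, where $X^*$ is the completion. The complex $ECC(X)$ of \cite{CGHH} is generated by orbit sets in which hyperbolic orbits have multiplicity one. Its differential counts $J$-holomorphic currents of ECH index one. For $Z\in H_2(X,\bs\gamma,\bs\gamma')$ the ECH index is
$$I(Z)=c_\tau(Z)+Q_\tau(Z)+CZ_\tau(\bs\gamma)-CZ_\tau(\bs\gamma'),$$
and it is additive in $Z$; see \cite{Hu}. The contact class is the class of the empty set.

The homology $ECH(X)$ depends only on the contact structure and is unchanged by attaching a contact $1$-handle. Both statements hold compatibly with homology classes and contact classes \cite[Theorem~1.2 and Section~6]{KS}. We take $ECH(M(1),\xi)$ as our model for $\widehat{ECH}(M,\xi)$; it agrees with the cone of the $U$-map by \cite[Theorem~10.3.1]{CGH0}.

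\subsection{Sutured monopole homology}

For a balanced sutured manifold $X$, let $\rk(X)$ be the dimension over $\F$ of its sutured monopole homology $SHM(X)$ \cite{KM}. This number is unchanged by reversing the orientation of $X$ or of its sutures, and by passing to Novikov coefficients. We write $\rk(\HH)$ when $X$ has diagram $\HH$.

\begin{thm}[{\cite[Theorem~1.6]{CGHs}}]\label{thm: ECH=SHM}
For every sutured contact manifold $X$ we have $\dim ECH(X)=\rk(X)$.
\end{thm}

This is proved by computing the ECH of a closure of $X$ and applying \cite{Ta}. The paper \cite{CGHs} also compares sutured ECH with sutured Heegaard Floer homology. That comparison depends on \cite{CGH2}, and we do not use it.

We need three properties of the rank.
\begin{enumerate}
\item[(M1)] A product has rank one, and attaching a product $1$-handle does not change the rank \cite{KM}.
\item[(M2)] Suppose that a curve in $R_+$ bounds a disk in $X$, and that each side of the curve can be joined to the sutures within its complement in $R_+$. Then $\rk(X)=0$. This is the adjunction inequality \cite{KM}, since the distinguished surface of a closure compresses along a nonseparating curve.
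\item[(M3)] If a properly embedded disk $F$ meets the sutures in four points, then $\rk(X)\leq\rk(X_F)+\rk(X_{-F})$, where $X_{\pm F}$ are the sutured decompositions of $X$ along $\pm F$.
\end{enumerate}
Property (M3) is the bypass exact triangle of \cite{BS}, applied to an arc of $\bdry F$ through three of the four points. In the other two terms of the triangle $F$ is a product disk, and cutting along it gives $X_F$ and $X_{-F}$.

\section{Rank computations}\label{section: rank}

We first treat diagrams without inner regions, and then diagrams whose inner regions form a single polygon.

\subsection{First rank calculation}

\begin{lemma}\label{lemma: no inner}
If a diagram $\HH$ has no inner region, then $\rk(\HH)\leq\#\G(\HH)$.
\end{lemma}

\begin{proof}
The sutured manifold is $\Sigma\times[-1,1]$ with $2$-handles attached along $\bs\alpha\times\{-1\}$ and $\bs\beta\times\{1\}$. We argue by induction on the number of crossings. If there are no curves, the rank is one by (M1). If there are curves but no crossings, the rank is zero by (M2), applied to $\alpha_1\times\{1\}$.

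Let $v\in\alpha_i\cap\beta_j$. Since no region is inner, we can join $v$ to $\bdry\Sigma$ by four arcs, one leaving through each quadrant, which meet each other and the curves only at $v$. Let $P$ be a thin neighborhood of their union. Its frontier consists of a pair of arcs $P_\alpha$, each crossing $\alpha_i$ once, and a pair $P_\beta$, each crossing $\beta_j$ once. The disk
$$F=(P\times\{0\})\cup(P_\alpha\times[0,1])\cup(P_\beta\times[-1,0])$$
is properly embedded and meets the sutures four times.

Cutting along $F$ leaves $\overline{\Sigma-P}\times[-1,1]$, two $1$-handles $P\times[-1,0]$ and $P\times[0,1]$, and the $2$-handles. The $2$-handle of $\alpha_i$ runs once over the first $1$-handle, and that of $\beta_j$ runs once over the second. No other $2$-handle meets them.

For one orientation of $F$, the copy of $F$ on the first $1$-handle lies in $R_+$ and the copy on the second lies in $R_-$. Both are then product $1$-handles. The result has the diagram $\HH_0$ obtained by replacing $P$ with two disjoint bands, one carrying $\alpha_i$ and the other $\beta_j$.

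For the opposite orientation, the first $1$-handle is attached to $R_-$ and is cancelled by the $2$-handle of $\alpha_i$. Likewise the second is cancelled by the $2$-handle of $\beta_j$. The result has the diagram $\HH_1$ obtained by removing $P$ and erasing $\alpha_i$ and $\beta_j$.

If $\HH_0$ or $\HH_1$ is disconnected, we reconnect it by a band, as (M1) allows. Both diagrams have fewer crossings than $\HH$ and no inner region. The generators of $\HH_1$ correspond to the generators of $\HH$ which contain $v$, and those of $\HH_0$ to the others. The lemma now follows from (M3).
\end{proof}

\subsection{Second rank calculation}

Suppose that the inner regions of $\HH$ are bigons and squares, and that together they form an embedded closed bigon or rectangle $D_0$ with convex corners. We call a generator {\em sparse} if it has no point in $D_0$ when $D_0$ is a bigon, and at most one point in $D_0$ when $D_0$ is a rectangle.

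\begin{lemma}\label{lemma: polygon}
In this situation $\rk(\HH)$ is at most the number of sparse generators.
\end{lemma}

\begin{proof}
Let $P$ be a disk slightly larger than $D_0$. We will change the diagram inside $P$, keeping the sutured manifold, so that the new generators correspond to the sparse ones and every region in $P$ reaches $\bdry P$. The regions of $\HH$ outside $D_0$ all meet $\bdry\Sigma$, so the new diagram will have no inner region, and Lemma~\ref{lemma: no inner} will apply.

Suppose that $D_0$ is a bigon. Every $\alpha$-arc in $D_0$ ends on the $\beta$-side, and vice versa. Hence the endpoints of the $\alpha$-arcs and of the $\beta$-arcs of $P$ lie in complementary intervals of $\bdry P$. An isotopy in $P$ makes all these arcs disjoint, and this is the required change.

Suppose that $D_0$ is a rectangle. Its Euler measure is zero, so it consists of squares, and the curves form a grid in $P$. Draw the $\alpha$-arcs horizontally. Attach a tube with one foot to the left of the $\beta$-arcs and one to the right, and reroute all the $\alpha$-arcs over it. Add the belt circle $\beta'$ of the tube. Add also a circle $\alpha'$ which runs over the tube once and returns across all the $\beta$-arcs. Sliding the $\alpha$-arcs over $\alpha'$ and destabilizing recovers $\HH$.

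In the modified $P$, a generator uses either the single point $\alpha'\cap\beta'$, or one point of $\beta'$ on an $\alpha$-arc together with one point of $\alpha'$ on a $\beta$-arc. These choices correspond to using no point or one point of the grid. Finally, cutting the modified $P$ along $\alpha'\cup\beta'$ gives an annulus in which every remaining arc joins the two boundary components. Thus every region reaches $\bdry P$.
\end{proof}

\section{The ECH complex of a nice diagram}\label{section: complex}

From now on $\HH$ is the diagram of $(S,\hh)$, made nice by Theorem~\ref{thm: nice}(1). We write $\G=\G(\HH)$, and $\mathcal R$ for the set of inner regions. For each $r\in\mathcal R$ fix a small closed disk $\Delta_r\subset r\cap int(S)$. Given $T\subset\mathcal R$, let $S_T$ and $\HH_T$ be obtained from $S$ and $\HH$ by removing a smaller open disk from each $\Delta_r$, $r\in T$. The inner regions of $\HH_T$ are those not in $T$.

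\subsection{Construction of the contact manifolds $X_T$}

\subsubsection{Liouville forms}

Fix a Liouville form $\eta$ on $S$. The surface $S_T$ has a Liouville form $\eta_T$ which equals $\eta$ outside the disks $\Delta_r$, $r\in T$. Indeed, near $\bdry\Delta_r=\{\rho=\rho_0\}$ we can write $\eta=\rho\,d\theta+d\phi$ with $\rho_0>0$. Replace $\Delta_r$ by the annulus $\{-1\leq\rho\leq\rho_0\}$ with this form, cutting off $\phi$ away from $\rho=\rho_0$. The Liouville vector field $\rho\,\bdry_\rho$ points outward along $\rho=-1$.

Let $\widehat S_T$ be the completion. We give $\widehat S_T\times\R$ the contact form $\lambda=dt+\eta_T$, whose Reeb vector field is $\bdry_t$.

\subsubsection{The Legendrian link}

On the end $[0,\infty)\times\bdry S$ write $\eta=e^\sigma d\theta$. We may assume that the arcs $a_i$ and $b_i$ are radial near $\bdry S$. For $t_0\gg0$, lift each $a_i$ to a Legendrian arc starting at height $t_0$, and each $b_i$ to one starting at height $-t_0$.

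Over each short interval, join the end of $a_i$ to the end of $b_i$ by a U-turn in $[0,\infty)\times\bdry S$ along which $\theta$ is nondecreasing. Its Legendrian lift satisfies $dt=-e^\sigma d\theta$. We choose the U-turn so that its lift joins the two lifted arcs and crosses $\{t=0\}$ transversely, with $\sigma$ increasing while $t>0$ and decreasing while $t<0$.

This gives a Legendrian link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_{2g}$, the same for all $T$. Write $\Lambda_i^\pm=\Lambda_i\cap\{\pm t>0\}$. The Reeb chords of $\Lambda$ correspond to the points of $V$: the chord $v\in a_i\cap b_j$ rises from $\Lambda_j^-$ to $\Lambda_i^+$. The bounded regions of the projection of $\Lambda$ to $\widehat S$ correspond to the inner regions of $\HH$. The only difference is that each lobe now ends in a U-turn instead of a corner at $o_i$. When a U-turn is traversed from $\Lambda_i^+$ to $\Lambda_i^-$, its lobe lies on the left.

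Take a large box in $\widehat S_T\times\R$, that is, the product of a compact Liouville domain and an interval. Let $X_T$ be the sutured contact manifold obtained from it by contact $(+1)$-surgery on $\Lambda$. We write $X=X_\varnothing$.

\begin{lemma}\label{lemma: topology}
The contact manifold $X$ is $(M(1),\xi)$ with contact $1$-handles attached. For every $T$ we have $\dim ECH(X_T)=\rk(\HH_T)$.
\end{lemma}

\begin{proof}
Let $Y$ be the sum of $t\,\bdry_t$ and the Liouville vector field. It is a contact vector field with $\lambda(Y)=t$. Away from the skeleton of $S_T\times\{0\}$, its flow lines form a closed surface. Each cross-section of the flow is a convex surface with dividing set $\{t=0\}$, and bounds a standard contact handlebody.

We claim that $\Lambda$ embeds in the surface of flow lines. In $\{t>0\}$, identify the flow lines with the points of $\widehat S_T\times\{t_0\}$. On the lifts of the $a_i$ the function $t/t_0$ is $C^1$-close to $1$, so these lifts map to disjoint arcs close to the $a_i$. Each upper half of a U-turn maps into the end over its own short interval, to an arc along which $\sigma-\log(t/t_0)$ increases. The same holds in $\{t<0\}$, and $\Lambda$ is transverse to $\{t=0\}$. This proves the claim.

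Hence $\Lambda$ lies on a cross-section, where $\Lambda_i$ is isotopic to $\kappa_i$. The lemma follows from (C1), (C2), (M1) and Theorem~\ref{thm: ECH=SHM}.
\end{proof}

\subsubsection{The contact form}

We use the standard model for the surgery; compare \cite{FH,Av}. On an immersed strip around the projection of $\Lambda_i$, choose coordinates $(q,p)\in(\R/2\Z)\times[-3\epsilon,3\epsilon]$ such that:
\begin{itemize}
\item $d\eta=dq\wedge dp$, and $\Lambda_i$ lies over $\{p=0\}$;
\item $\Lambda_i^+$ lies over $\{0<q<1\}$ and $\Lambda_i^-$ over $\{1<q<2\}$;
\item at each point of $V$, the two charts differ by a translation and a rotation through $\pm\pi/2$.
\end{itemize}
For the last condition, first choose Darboux charts at the crossings in which the two branches are the axes, and then extend them along the curves. After adding a function of $(q,p)$ to $t$, we get a coordinate $u$ near $\Lambda_i$ with $\Lambda_i=\{u=p=0\}$ and $\lambda=du-p\,dq$.

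Fix a nonincreasing function $f_1:\R\to[0,2]$ which equals $2$ near $(-\infty,-1]$ and $0$ near $[1,\infty)$. We require that $f_1'$ be even, and negative wherever $0<f_1<2$. Put $f(p)=f_1(p/\epsilon)$, so that $f(0)=1$. The map
$$(u,q,p)\longmapsto\Big(u+\int_{-\epsilon}^pwf'(w)\,dw,\ q+f(p),\ p\Big)$$
preserves $\lambda$ and is the identity for $|p|\geq\epsilon$. We use it to glue the underside of the annulus $\{u=0,\ |p|\leq\epsilon\}$ to the upper side of its image. The regluing is a left-handed Dehn twist, and it realizes contact $(+1)$-surgery.

We call this annulus the {\em $i$th annulus}. The Reeb flow on $X_T$ is vertical, except that a trajectory which reaches an annulus at $(q,p)$ leaves it at $(q+f(p),p)$. The function $p$ is still well defined on the surgered neighborhood of $\Lambda_i$. We fix $\epsilon>0$ small.

\subsection{Reeb orbits}

A {\em cyclic word} is a cyclic sequence of chords $v_1\cdots v_m$ in which $v_{k+1}$ starts on the component of $\Lambda$ where $v_k$ ends.

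\begin{lemma}\label{lemma: orbits}
The closed Reeb orbits of $X_T$, including multiple covers, correspond bijectively to cyclic words. They are all hyperbolic. Along each chord, the unstable direction is $O(\epsilon)$-close to the direction $\bdry_p$ of the upper strand.
\end{lemma}

\begin{proof}
A trajectory leaving an annulus escapes upward unless it follows a chord to another annulus. Hence every closed orbit determines a cyclic word $v_1\cdots v_m$.

Let $q_v^+\in(0,1)$ and $q_v^-\in(1,2)$ be the $q$-coordinates of the top and bottom of $v$. Let $p_k$ be the $p$-coordinate of the orbit at the top of $v_k$. By our choice of charts, the orbit reaches this annulus at $q=q^+_{v_k}\pm p_{k-1}$ and must leave it at $q=q^-_{v_{k+1}}\pm p_{k+1}$. The orbits with the given word are therefore the solutions in $[-\epsilon,\epsilon]^m$ of
$$f(p_k)=q^-_{v_{k+1}}-q^+_{v_k}\pm p_{k-1}\pm p_{k+1},\qquad k\in\Z/m\Z,$$
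where the signs are determined by the word. The right-hand sides lie in a compact subinterval of $(0,2)$ independent of $\epsilon$, on which $f^{-1}$ has derivative $O(\epsilon)$. By the contraction principle there is exactly one solution.

The linearized flow satisfies $f'(p_k)\dot p_k=\pm\dot p_{k-1}\pm\dot p_{k+1}$, where $1/f'(p_k)=O(\epsilon)$. This recurrence has no nonzero solution that is bounded on $\Z$, so the orbit is hyperbolic. A solution that decays as $k\to-\infty$ has $\dot p_{k-1}=O(\epsilon)\dot p_k$, which is the last assertion.
\end{proof}

Thus all the complexes $ECC(X_T)$ have the same underlying vector space $C$. It is spanned by the finite sets $\bs\gamma$ of simple orbits, and simple orbits correspond to primitive words.

Define a function $c(\bs\gamma)$ on the crossings of $\HH$ as follows. Its value at $v\in V$ is the number of times $\bs\gamma$ follows the chord $v$. Its value at $o_i$ is one minus the number of times $\bs\gamma$ crosses the $i$th annulus. This gives a splitting $C=\bigoplus_cC_c$.

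If ${\bf x}\in\G$, then for each $i$ the set ${\bf x}\cap V$ contains either one chord ending on $\Lambda_i$ and one starting there, or none of either kind. These chords assemble into cyclic words in just one way. Hence $C_{\bf x}$ is spanned by a single orbit set $\bs\gamma_{\bf x}$. Note that $\bs\gamma_{\bf o}=\varnothing$.

\subsection{Domains and holomorphic curves}

A vertical line over a point outside the strips $\{|p|\leq\epsilon\}$ is a complete Reeb trajectory of $X^*$. We orient it upward. For $Z\in H_2(X,\bs\gamma,\bs\gamma')$, the intersection number of $Z$ with such a line depends only on the region of the projection below the line, and is zero if that region is unbounded. These numbers define a domain $D(Z)$, which is additive in $Z$.

Let $|v|$ be the length of the chord $v$, and put $\mathcal E(c)=\sum_{v\in V}|v|\,c(v)$.

\begin{lemma}\label{lemma: domains}
Let $Z\in H_2(X,\bs\gamma,\bs\gamma')$ and $D=D(Z)$. Then:
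\begin{enumerate}
\item $\delta D=c(\bs\gamma)-c(\bs\gamma')$;
\item $Z$ is determined by $\bs\gamma$, $\bs\gamma'$ and $D$;
\item $\mathcal E(c(\bs\gamma))-\mathcal E(c(\bs\gamma'))$ is the $d\eta$-area of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $v\in V$, take the square of side $4\epsilon$ centered at $v$ at height $t=0$. To its two sides which cross ${\bf a}$, attach vertical strips going down. To the other two sides attach vertical strips going up. The resulting disk misses the annuli, and $\bs\gamma$ meets it positively $c(\bs\gamma)(v)$ times. Its boundary consists of the vertical lines in the four quadrants, oriented upward in the positive quadrants and downward in the negative ones. The intersection of $\bdry Z$ with this disk equals the intersection of $Z$ with its boundary, which proves (1) at $v$. The equality at $o_i$ follows because both sides sum to zero over $\alpha_i$.

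(2) Suppose that $Z\in H_2(X)$ has $D(Z)=0$. The core of the $i$th surgery torus is isotopic to a meridian of $\Lambda_i$, which is homologous relative to $\bdry X$ to a difference of two vertical lines. So $Z$ has intersection number zero with every core, and it comes from $H_2((\widehat S\times\R)-\Lambda)$. Since $H_2(\widehat S\times\R)=0$, this group is generated by the tori around the $\Lambda_i$. These bound in $X$, so $Z=0$.

(3) Lift the boundary of an inner region $r$ to a loop made of arcs of $\Lambda$ and chords. The loop ascends a chord at each positive corner and descends one at each negative corner. By Stokes' theorem the area of $r$ is $\sum_{v\in V}|v|\,\delta r(v)$. Now apply (1).
\end{proof}

Fix a generic tailored $J$ on $\R\times X^*$. The product of $\R$ with a vertical line is $J$-holomorphic, so every holomorphic current has a nonnegative domain. We can therefore write the differential of $ECC(X)$ as
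$$\bdry=\sum_{D\geq0}\bdry_D,$$
where $\bdry_D$ counts the currents with domain $D$. Let $\bdry^T$ be the sum of those $\bdry_D$ for which $D$ vanishes on every region of $T$.

\begin{lemma}\label{lemma: blocking}
$(C,\bdry^T)$ is the complex $ECC(X_T)$ for a suitable almost complex structure. In particular, $\dim H(C,\bdry^T)=\rk(\HH_T)$.
\end{lemma}

\begin{proof}
Let $U$ be the complement in $X^*$ of the sets $\Delta_r\times\R$, $r\in T$. It is also a subset of $X_T^*$, with the same contact form, and it contains all the closed orbits. In both manifolds the complement of $U$ is a union of vertical Reeb lines. Extend $J|_{\R\times U}$ to a tailored almost complex structure on $\R\times X_T^*$.

By positivity of intersections, a current in $\R\times X^*$ lies in $\R\times U$ if and only if its domain vanishes on $T$. In $X_T^*$, each line outside $U$ can be moved to infinity through the new end without meeting a closed orbit. It therefore has intersection number zero with every current, and so every current lies in $\R\times U$. Hence the two differentials count the same curves, with the same indices and the same regularity. The last assertion follows from Lemma~\ref{lemma: topology}.
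\end{proof}

\subsection{Indices}

\begin{lemma}\label{lemma: index}
If ${\bf x},{\bf y}\in\G$ and $Z\in H_2(X,\bs\gamma_{\bf x},\bs\gamma_{\bf y})$, then $I(Z)=\mu(D(Z))$. Moreover, $[\bs\gamma_{\bf x}]\in H_1(X)$ is the image of $A({\bf x})\in H_1(M(1))$.
\end{lemma}

\begin{proof}
Write $D=D(Z)$, so that $\delta D={\bf x}-{\bf y}$. We repeatedly use the pointwise identity $({\bf x}+{\bf y})({\bf x}-{\bf y})={\bf x}-{\bf y}$. Put
$$k=\sum_{v\in V}\delta D(v),\qquad n'=\sum_{v\in V}({\bf x}(v)+{\bf y}(v))\,n_v(D).$$
Let $e'(D)$ be the Euler measure of $D$ in the projection of $\Lambda$, where the lobes have no corner at $o_i$. Let $l_i$ be the sum of the multiplicities of $D$ in the two lobes at $o_i$. Then
$$l_i=4n_{o_i}(D)={\bf y}(o_i)-{\bf x}(o_i),\qquad \textstyle\sum_il_i=k.$$
Hence $e(D)=e'(D)-k/4$, while the points $o_i$ contribute $k/4$ to the sum in $\mu(D)$. This gives
\begin{equation}\label{eqn: mu}
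\mu(D)=e'(D)+n'.
\end{equation}

Choose a nonvanishing section $\tau$ of the contact structure near the surgered link and the chords, as follows. Near $\Lambda_i$ it satisfies $dp(\tau)>0$, and it projects to $\bdry_p$ outside a thin layer around the annulus. Going up the chord $v$, it turns through an angle $s_v\pi/2$, where $s_v=\pm1$, from the vector $\bdry_p$ of the lower strand to that of the upper strand. Put $s=\sum_{v\in V}s_v\,\delta D(v)$.

\s\n{\em Step 1 (The Conley-Zehnder term).} Along a chord $v$ the unstable direction has constant projection, so it turns through $-s_v\pi/2$ relative to $\tau$. In crossing an annulus it stays in $\{dp>0\}$ and is sheared from nearly $\bdry_p$ to nearly $-\bdry_q$, because $f'\ll0$. This is a turn through $+\pi/2$, up to small errors which cancel around the orbit. The Conley-Zehnder index of a hyperbolic orbit is the total angle divided by $\pi$. Thus $CZ_\tau(\bs\gamma_{\bf x})=\sum_{v\in V}{\bf x}(v)(1-s_v)/2$, and
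\begin{equation}\label{eqn: CZ}
CZ_\tau(\bs\gamma_{\bf x})-CZ_\tau(\bs\gamma_{\bf y})=(k-s)/2.
\end{equation}

\s\n{\em Step 2 (The Chern class).} The part of $X$ over the strips retracts onto the neighborhood where $\tau$ is defined, so $\tau$ extends over it without zeros. We extend $\tau$ over the remaining regions with zeros along vertical lines. Over an inner region $r$, the total multiplicity of these lines is the winding number of $\tau$ along the lift of $\bdry r$ used in Lemma~\ref{lemma: domains}(3).

Along the sides of $r$ the vector $\tau$ is normal to $\bdry r$, which contributes $e'(r)$. A corner at $v$ contributes $s_v/4$ if it is positive and $-s_v/4$ if it is negative. Therefore
\begin{equation}\label{eqn: c}
c_\tau(Z)=e'(D)+s/4.
\end{equation}

\s\n{\em Step 3 (The self-intersection term).} Let $G\subset X$ be the graph formed by:
\begin{itemize}
\item the chords;
\item the arcs $\Lambda_i^+$ pushed slightly below the annuli, and the arcs $\Lambda_i^-$ pushed slightly above them;
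\item for each $i$, the Reeb segment in $\{p=0\}$ which crosses the $i$th annulus from $q=1/2$ to $q=3/2$.
\end{itemize}
The link $\bs\gamma_{\bf x}$ crosses each annulus at most once. Slide each crossing point to $(q,p)=(1/2,0)$, keeping the nearby part of the link in a level set of $p$. This is an isotopy, through links transverse to $\tau$, from $\bs\gamma_{\bf x}$ to a link $L_{\bf x}\subset G$. Treat $\bs\gamma_{\bf y}$ in the same way, and regard $Z$ as a chain with boundary $L_{\bf x}-L_{\bf y}$. The pushoffs $L^\pm_{\bf x}$ and $L^\pm_{\bf y}$ in the directions $\pm\tau$ are disjoint from $G$.

To compute $Q_\tau(Z)$, represent $Z$ in $[-1,1]\times X$ by
$$[0,1]\times L_{\bf x}+\{0\}\times Z+[-1,0]\times L_{\bf y}.$$
Intersect this chain with a copy displaced along $\tau$, whose middle part is moved slightly up or slightly down in $[-1,1]$. The two choices give $Z\cdot(L_{\bf x}^-+L_{\bf y}^+)$ and $Z\cdot(L_{\bf x}^++L_{\bf y}^-)$. Averaging,
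$$Q_\tau(Z)=\tfrac12\,Z\cdot(L_{\bf x}^++L_{\bf x}^-)+\tfrac12\,Z\cdot(L_{\bf y}^++L_{\bf y}^-).$$

Suppose that $o_i\notin{\bf x}$. Near $\Lambda_i$ the graph $G$ lies in $\{p=0\}$, so we can move $L_{\bf x}^\pm$ out to $p=\pm2\epsilon$ without meeting $G$. During this move $f$ changes from $1$ to $0$ for $L^+_{\bf x}$, and from $1$ to $2$ for $L^-_{\bf x}$. As a result, $L^+_{\bf x}$ runs from $\Lambda_i^+$ to $\Lambda_i^-$ on the side $p>0$, passing $q=1$ with $q$ increasing. Similarly $L^-_{\bf x}$ runs on the side $p<0$, passing $q=0$ with $q$ decreasing. Each is on the left of $\Lambda_i$ for its own direction of travel. Hence one passes through each of the two lobes at $o_i$.

Along a chord $v\in{\bf x}$, the two pushoffs pass through opposite quadrants. These are the positive quadrants if $s_v=1$ and the negative ones if $s_v=-1$.

Now push the portions beside $\Lambda_i^+$ up to $R_+$ and the portions beside $\Lambda_i^-$ down to $R_-$. This avoids $G$. Relative to $\bdry X$, it turns $L^+_{\bf x}+L^-_{\bf x}$ into a sum of upward lines in those quadrants and downward lines in those lobes. Thus
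$$\tfrac12\,Z\cdot(L_{\bf x}^++L_{\bf x}^-)=\sum_{v\in V}{\bf x}(v)\Big(n_v(D)+\frac{s_v}{4}\,\delta D(v)\Big)-\frac12\sum_i(1-{\bf x}(o_i))\,l_i.$$
Adding the same formula for ${\bf y}$ gives
\begin{equation}\label{eqn: Q}
Q_\tau(Z)=n'+s/4-k/2.
\end{equation}

The sum of \eqref{eqn: CZ}, \eqref{eqn: c} and \eqref{eqn: Q} is $e'(D)+n'$, which equals $\mu(D)$ by \eqref{eqn: mu}.

\s For the last assertion, recall that $\bs\gamma_{\bf x}$ is homotopic to $L^+_{\bf x}$. The portion of $L^+_{\bf x}$ beside $\Lambda_i$ can be drawn below $\Lambda_i^+$, through a lobe, and above $\Lambda_i^-$. It is then a pushoff of an arc of $\Lambda_i$ into the handlebody of Lemma~\ref{lemma: topology}. Together with the chords, these pushoffs form the cycle which defines $A({\bf x})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: iso}}\mbox{}

\s\n{\em Step 1 (Curves with domain zero).} By Lemma~\ref{lemma: domains}(1), the differential $\bdry_0=\bdry^{\mathcal R}$ preserves each $C_c$. The diagram $\HH_{\mathcal R}$ has no inner region, so Lemmas~\ref{lemma: blocking} and \ref{lemma: no inner} give
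$$\dim H(C,\bdry_0)\leq\#\G.$$
Each one-dimensional summand $C_{\bf x}$, ${\bf x}\in\G$, already contributes one to the left-hand side. Hence $(C_c,\bdry_0)$ is acyclic for every $c\notin\G$.

\s\n{\em Step 2 (Cancellation).} Call two orbit sets equivalent if they are joined by a class $Z$ with $D(Z)=0$. Such a class is unique by Lemma~\ref{lemma: domains}(2). So the ECH index gives a relative $\Z$-grading on the span of each equivalence class, and $\bdry_0$ preserves this span and has degree $-1$.

Let $\iota:\F\G\to C$ be the inclusion ${\bf x}\mapsto\bs\gamma_{\bf x}$, and let $\pi:C\to\F\G$ be the projection. By Step~1 there is a map $\mathsf H:C\to C$, which preserves the span of each equivalence class and has degree $+1$ on it, such that
$$\bdry_0\mathsf H+\mathsf H\bdry_0=1+\iota\pi,\qquad \mathsf H^2=0,\qquad \mathsf H\iota=0,\qquad \pi\mathsf H=0.$$
For a nonzero domain $D\geq0$ define
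$$d_D=\sum\pi\,\bdry_{D_1}\mathsf H\,\bdry_{D_2}\mathsf H\cdots\mathsf H\,\bdry_{D_m}\,\iota,$$
where the sum is over all ordered decompositions $D=D_1+\dots+D_m$ into nonzero nonnegative domains. Let $d^T$ be the sum of those $d_D$ for which $D$ vanishes on $T$.

The function $\mathcal E$ is nonnegative on orbit sets and is preserved by $\mathsf H$. By Lemma~\ref{lemma: domains}(3), each $\bdry_D$ with $D\neq0$ lowers it by at least the smallest area of an inner region. Hence $\mathsf H(\bdry^T-\bdry_0)$ is locally nilpotent. The homological perturbation lemma \cite{Cr} then says that $d^T$ is a differential and that
$$\iota^T=\sum_{m\geq0}\big(\mathsf H(\bdry^T-\bdry_0)\big)^m\iota:\ (\F\G,d^T)\longrightarrow(C,\bdry^T)$$
is a quasi-isomorphism. Note that the maps $d_D$ do not depend on $T$.

\s\n{\em Step 3 (Only empty polygons are counted).} Suppose that $\langle d_D{\bf x},{\bf y}\rangle\neq0$. Then some term of $d_D$ joins $\bs\gamma_{\bf x}$ to $\bs\gamma_{\bf y}$ by $m$ classes of index $1$ and $m-1$ classes of index $-1$. Their sum $Z$ has $I(Z)=1$ and $D(Z)=D$. By Lemmas~\ref{lemma: domains} and \ref{lemma: index}, $D$ goes from ${\bf x}$ to ${\bf y}$ and $\mu(D)=1$. By Theorem~\ref{thm: nice}(2), it is an empty polygon.

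\s\n{\em Step 4 (Every empty polygon is counted).} Let $D_0$ be an empty polygon from ${\bf x}$ to ${\bf y}$. Let $T$ be the set of inner regions not contained in $D_0$. The complex $(\F\G,d^T)$ splits into {\em blocks}, where two generators belong to the same block if they are joined by a domain supported in $D_0$.

The telescoping property of $\delta$ has two consequences. First, the domain joining two generators of a block is unique. Indeed, if $D$ is supported in $D_0$ and $\delta D=0$, then the jump of $D$ across each arc of $\bs\alpha\cap D_0$ or $\bs\beta\cap D_0$ is constant along that arc and is zero just beyond its ends; hence $D=0$. Second, two generators of a block agree outside $D_0$ and have the same number of points on each of these arcs.

It follows that every sparse generator is alone in its block, since a point of a grid is determined by its row and its column. It also follows that the block of ${\bf x}$ is $\{{\bf x},{\bf y}\}$, since every generator of that block meets $D_0$ only in corners, and uses each side once.

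Each sparse generator contributes one to the homology of $d^T$. On the other hand, by Step~2 and Lemmas~\ref{lemma: blocking} and \ref{lemma: polygon}, the dimension of this homology is at most the number of sparse generators. So all the other blocks are acyclic, and in particular $\{{\bf x},{\bf y}\}$ is. The only possible differential on this block is ${\bf x}\mapsto\langle d_{D_0}{\bf x},{\bf y}\rangle\,{\bf y}$. Therefore $\langle d_{D_0}{\bf x},{\bf y}\rangle=1$.

\s\n{\em Step 5 (Conclusion).} By Steps 3 and 4 and Theorem~\ref{thm: nice}(2), the complex $(\F\G,d^\varnothing)$ is $\widehat{CF}(-M)$. Hence
$$\iota^\varnothing:\widehat{CF}(-M)\to ECC(X)$$
is a quasi-isomorphism. It sends ${\bf o}$ to the empty set, because $\bdry_D\varnothing=0$ for all $D$. It sends ${\bf x}$ to a sum of orbit sets homologous to $\bs\gamma_{\bf x}$, and these lie in the class $A({\bf x})$ by Lemma~\ref{lemma: index}. Finally, Lemma~\ref{lemma: topology} and Section~\ref{subsection: ECH} identify $ECH(X)$ with $\widehat{ECH}(M,\xi)$, compatibly with homology classes and contact classes. This proves Theorem~\ref{thm: iso}.\qed

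\section{Stabilization}\label{section: stab}

We deduce Theorem~\ref{thm: stab} from the adjunction inequality. The argument is independent of Section~\ref{section: complex}.

\subsection{The setup}

Give $N$ a contact form as in \cite[Section~2]{CGH1}. Its Reeb flow is transverse to the pages, and $\bdry N$ carries two distinguished orbits $e$ and $h$. The complex $ECC_j(N)$ is generated by the orbit sets which meet a page $j$ times, and $\mathfrak I_j$ is the chain map $\bs\gamma\mapsto e\bs\gamma$. This map is injective. Its cokernel is the complex $ECC^\sharp_{j+1}(N)$ generated by the orbit sets which do not contain $e$.

Let $M(K)$ be the complement of the binding, with two meridional sutures. We quote the following results.
\begin{enumerate}
\item[(S1)] $\widehat{ECH}(M)\simeq\varinjlim ECH_j(N)$ \cite{CGH0}. The contact form can be chosen, with the given first return map, so that $ECH_{2g}(N)\simeq PFH_{2g}(N)$ \cite[Section~3.6]{CGH1}.
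\item[(S2)] There is a sutured contact structure $\xi_K$ on $M(K)$ such that
$$ECH_j^\sharp(N)\simeq\bigoplus_{A\cdot[S]=j}ECH(M(K),\xi_K,A);$$
see \cite[Theorem~10.3.2]{CGH0} and \cite[Section~2.4]{CGHs}.
\item[(S3)] The right-hand side of (S2) is isomorphic to the knot monopole homology of $(-M,-K)$ in Alexander grading $j+d_0$, where $2d_0=\langle c_1(\mathfrak s_{\xi_K}),[S]\rangle$. This is \cite[Corollary~1.12]{CGHs}, the graded form of Theorem~\ref{thm: ECH=SHM} for knot complements.
\item[(S4)] Knot monopole homology vanishes in Alexander grading $d$ if $|d|>g$. This is the adjunction inequality; see \cite[Section~5]{KM}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm: stab}}

The group $ECH^\sharp_0(N)$ is generated by the empty set, so it is nonzero. By (S2)--(S4), this forces $d_0\geq-g$. If $j\geq2g$, then $j+1+d_0>g$, and the same three statements give $ECH^\sharp_{j+1}(N)=0$. The exact sequence
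$$0\to ECC_j(N)\xrightarrow{\ \mathfrak I_j\ }ECC_{j+1}(N)\to ECC^\sharp_{j+1}(N)\to0$$
now shows that $\mathfrak I_j$ is a quasi-isomorphism. By (S1), we conclude that $\widehat{ECH}(M)\simeq ECH_{2g}(N)\simeq PFH_{2g}(N)$.\qed

\end{document}
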